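\documentclass[11pt]{article}

\usepackage[a4paper]{geometry}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\fin}{\begin{flushright}$\square$\end{flushright}}

\title{Rigidity of stationary measures for uniformly expanding volume-preserving actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the stationary measures of random walks by volume-preserving $C^{1+\alpha}$ diffeomorphisms of a closed manifold which expand, on average, the tangent planes of every intermediate dimension. Every stationary measure is invariant, and an ergodic one is either carried by a finite orbit or is the normalized volume of an invariant set. The dimension of the manifold is arbitrary and nothing else is assumed about the Lyapunov exponents. As applications, we obtain equidistribution of infinite orbits when the volume is ergodic, and we treat perturbations of homogeneous actions. The proof blows up a singular measure into a family of convex functions on the Euclidean structures of the tangent spaces.
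\end{abstract}

\setlength{\parindent}{0cm}
\setlength{\parskip}{5pt}

\section{Introduction}

Let $\mu$ be a probability measure on a group acting on a compact space. A probability measure $\nu$ on this space is \emph{stationary} if $\nu=\int g_*\nu\,\dd\mu(g)$. Stationary measures always exist, and they describe the distribution of random orbits. Furstenberg \cite{Fur} called the action \emph{stiff} when all of them are invariant.

For Zariski-dense subgroups of $\mathrm{SL}_d(\Z)$ acting on the torus, stiffness is a theorem of Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and of Benoist and Quint \cite{BQ}. More precisely, an ergodic stationary measure is the Haar measure or is carried by a finite orbit. Benoist and Quint proved the same for homogeneous spaces of simple Lie groups. A central problem since then has been to extend this classification to actions by diffeomorphisms.

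Let $M$ be a closed manifold of dimension $d\geq2$ with a smooth volume $\vol$ of total mass one, and let $0<\alpha\leq1$. A \emph{conservative walk} is a Borel probability measure $\mu$ on $\mathrm{Diff}^1(M)$ whose support consists of volume-preserving maps and is bounded in the $C^{1+\alpha}$ norm. We write $\Gamma_\mu$ for the group generated by the support. Fix a smooth Riemannian metric $z_0$ with volume $\vol$.

The walk is \emph{uniformly expanding in every dimension} if, for each $1\leq k\leq d-1$, there is $n\geq 1$ such that $\int\log|\dd_xg\,\omega|\,\dd\mu^{*n}(g)>0$ for all $x\in M$ and all decomposable unit vectors $\omega\in\bigwedge^kT_xM$. By compactness and the chain rule, there are then $\kappa,a_0>0$ such that, for all these $k,x,\omega$,
\begin{equation}\label{UE}
\int\log|\dd_xg\,\omega|\,\dd\mu^{*n}(g)\geq\kappa n-a_0\qquad\text{for every }n\geq1.
\end{equation}
This condition is open in the $C^1$ topology, and every closed manifold of dimension at least two carries such walks \cite{Pot,Ell}. Does it force the classification to hold?

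Two cases are known. For $C^2$ diffeomorphisms of surfaces, the answer is positive by the work of Brown and Rodriguez Hertz \cite{BR}; see also Chung \cite{Chu}. In higher dimension, Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFR} obtained the classification for $C^\infty$ diffeomorphisms under further hypotheses, which exclude or control zero Lyapunov exponents. To our knowledge, the question has remained open for every $d\geq3$, even in class $C^\infty$. We answer it in all dimensions.

\begin{thm}\label{main}
Let $\mu$ be a conservative walk which is uniformly expanding in every dimension. Then every $\mu$-stationary probability measure is $\Gamma_\mu$-invariant, and is the sum of an absolutely continuous measure and of an atomic measure carried by finite orbits.

In particular, an ergodic stationary measure is the uniform measure on a finite orbit, or the normalized restriction of $\vol$ to an invariant set of positive volume.
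\end{thm}

Besides removing the extra hypotheses, this lowers the regularity to $C^{1+\alpha}$, also for surfaces. It has the following consequence for individual orbits.

\begin{cor}\label{equi}
Let $\mu$ be as in Theorem \ref{main} and let $x\in M$ have an infinite $\Gamma_\mu$-orbit. Every limit point of $\frac1N\sum_{n<N}\mu^{*n}*\delta_x$ is absolutely continuous. If $\vol$ is ergodic, these averages converge to $\vol$, and so every orbit is finite or dense.
\end{cor}

We do not address the ergodicity of $\vol$ itself, for which we refer to DeWitt and Dolgopyat \cite{DD}.

Our starting point is the rigidity criterion of Bouljihad \cite{Bou}: a countable group of affine transformations of a homogeneous space $G/\Lambda$ acts rigidly, in the sense of Popa, exactly when it preserves no probability measure on $\mathbb{P}(\mathfrak g)$. One half of this criterion goes back to Ioana \cite{Ioa} and Ioana and Shalom \cite{IS}. It blows up the diagonal, sending two nearby points to the direction of the logarithm of their quotient. A failure of rigidity then leaves a trace in the tangent space, where the action is linear and the trace can be ruled out.

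We apply this plan to a singular stationary measure. Let $\cH_x$ be the symmetric space of inner products on $T_xM$ which induce the given volume. A \emph{field} is a Borel section $x\mapsto z(x)\in\cH_x$ at bounded distance from $z_0$, and $g^*z$ is its pull-back by $g$. A probability measure $m$ on $\mathbb{P}(T_xM)$ gives a convex function on $\cH_x$, namely $z\mapsto\int\log(|v|_z/|v|_{z_0})\,\dd m(v)$. The trace left by a singular measure is a convex function of a more general kind, which we call a \emph{profile} (Definition \ref{defprof}).

\begin{thm}\label{blow}
Let $\mu$ be a conservative walk with a stationary probability measure which is non-atomic and singular with respect to $\vol$. Then there are a probability measure $\rho$ on $M$ and a Borel family of profiles $f_x:\cH_x\to\R$ such that:
\begin{itemize}
\item[(i)] $f_x$ is non-constant for $\rho$-almost every $x$;
\item[(ii)] for every $R$, the function $f_x$ is Lipschitz on the ball $B(z_0(x),R)$, uniformly in $x$;
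\item[(iii)] for every field $z$ and every $n\geq1$,
\[\iint\big[f_x(g^*z(x))-f_x(z(x))\big]\,\dd\mu^{*n}(g)\,\dd\rho(x)\leq0.\]
\end{itemize}
\end{thm}

Call a set $S$ of inner products \emph{irreducible} if no decomposition $W\oplus W'$ into non-zero subspaces is orthogonal for all $z\in S$. Profiles have a unique continuation property.

\begin{prop}\label{flat}
Every profile is convex. A profile which is constant on an irreducible closed convex set is constant.
\end{prop}

Let us indicate where profiles come from. We observe a random point through a small Gaussian noise of shape $z$, and we add up the information obtained at all scales until a large time $T$. Up to a bounded error, the result is a convex function of $z$, whose Laplacian measures the anisotropy of the conditional laws of the point. For a non-atomic singular measure the total anisotropy is infinite, and a Harnack inequality allows us to normalize by it. Inequality (iii) is the concavity of entropy. Uniform expansion will then force each $f_x$ to attain its minimum on an irreducible set.

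Several ingredients are borrowed. The derivatives of the information are computed in \cite{GSV,PP}, and the process of conditional laws is Eldan's stochastic localization \cite{Eld}, in the form given in \cite{EAM}. Summing entropy over scales is familiar from Hochman's work \cite{Hoc}. The principle that several incompatible product structures force a measure to be homogeneous underlies the Kac--Bernstein theorem and the high entropy method of Einsiedler and Katok \cite{EK}. Lemma \ref{ball} is a finite form of a classical comparison between convex functions and Busemann functions; see \cite{KLM}.

Section 2 takes place in $\R^d$ and ends with the proof of Proposition \ref{flat}. Theorem \ref{blow} is proved in Section 3. In Section 4 we deduce Theorem \ref{main} and Corollary \ref{equi}, and we apply them to perturbations of the actions on homogeneous spaces.

\section{Preliminaries}

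In this section, implicit constants depend only on $d$ and on the indicated subscripts. Norms of matrices and tensors are Hilbert--Schmidt norms.

\subsection{Convex functions on the space of inner products}

Let $\cH$ be the set of positive definite $d\times d$ matrices of determinant one. It is a Hadamard manifold, on which $\mathrm{SL}_d(\R)$ acts isometrically by $g^*z=g^{t}zg$. The geodesics through $z$ are the curves $z^{1/2}e^{uH}z^{1/2}$, with $H$ symmetric and traceless, and their speed is $|H|$. We identify the tangent vector with $H$. If $\dist(z,z')\leq\ell$, then $e^{-\ell}z'\leq z\leq e^\ell z'$.

\begin{lem}\label{ball}
Let $f:\cH\to\R$ be convex and let $z_*$ minimize $f$ on the closed ball $B(\Id,R)$. Assume that $z_*$ is not a global minimum. Then there are $\lambda>0$, numbers $c_1,\dots,c_{d-1}\geq0$ with $\sum c_k\geq d^{-1/2}$, and decomposable unit $k$-vectors $\omega_k$ such that, whenever $\dist(z,z')\leq R$,
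\[f(z)-f(z_*)\geq\lambda\Big(2\sum_kc_k\log|\omega_k|_{z'}-\frac{\dist(\Id,z')^2}{2R}\Big).\]
\end{lem}

\textbf{Proof:}

The point $z_*$ lies on the boundary of the ball. Let $\mathrm{Log}$ be the inverse of the exponential map at $z_*$. It is $1$-Lipschitz, since the curvature is non-positive. Put $u=R^{-1}\mathrm{Log}(\Id)$. By the Lagrange multiplier rule, $f$ has a subgradient $\lambda u$ at $z_*$ with $\lambda\geq0$, and $\lambda\neq0$ by assumption. Hence
\[f(z)-f(z_*)\geq\lambda\langle u,\mathrm{Log}\,z\rangle\geq\lambda(\langle u,\mathrm{Log}\,z'\rangle-R).\]
Let $r=\dist(z_*,z')$ and $\ell=\dist(\Id,z')$. From $\ell^2\geq R^2+r^2-2R\langle u,\mathrm{Log}\,z'\rangle$ we get $\langle u,\mathrm{Log}\,z'\rangle\geq r-\ell^2/2R$.

It remains to bound $r-R$ from below. Write $z_*=e^{RH}$ with $|H|=1$, and let $e_1,\dots,e_d$ be an orthonormal eigenbasis of $H$, with eigenvalues $h_1\leq\dots\leq h_d$. Set
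\[c_k=h_{k+1}-h_k,\qquad\omega_k=e_1\wedge\dots\wedge e_k,\qquad b(z)=2\sum_kc_k\log|\omega_k|_z.\]
Then $\sum c_k=h_d-h_1\geq d^{-1/2}$ and $b(z_*)=-R$. The differential of $b$ at $\Id$ is $K\mapsto-\tr(HK)$. The upper triangular group acts transitively on $\cH$ and changes $b$ by constants, so $b$ is $1$-Lipschitz. Thus $r-R\geq b(z')$.
\fin

\subsection{Information and anisotropy}

Let $\pi$ be a compactly supported probability measure on $\R^d$ and let $X$ have law $\pi$. For $J$ positive definite, let $N_J$ be the centred Gaussian law with covariance $J^{-1}$. An \emph{observation with precision $J$} is the sum of $X$ and of an independent variable of law $N_J$. Denote by $I_\pi(J)$ the mutual information between $X$ and this observation, and by $A_J$ the conditional covariance matrix of $X$ given the observation. We have $I_{g_*\pi}(J)=I_\pi(g^*J)$.

The function $I_\pi$ is smooth, and by \cite{GSV,PP} its first two derivatives are
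\begin{equation}\label{der}
I_\pi'(J)[K]=\tfrac12\E\tr(KA_J),\qquad I_\pi''(J)[K,K]=-\tfrac12\E\tr(KA_JKA_J).
\end{equation}
Using the observation itself as an estimator of $X$ gives $\E A_J\leq J^{-1}$. Two independent observations with precisions $J$ and $K$ are equivalent to one with precision $J+K$. The chain rule and the maximality of Gaussian entropy therefore give
\begin{equation}\label{chain}
I_\pi(J+K)\leq I_\pi(J)+\tfrac12\E\log\det(\Id+KA_J)\qquad(K\geq0).
\end{equation}

For $z\in\cH$ and $s\geq0$, write
\[C_s=e^sz^{1/2}A_{e^sz}\,z^{1/2}=c_s\Id+D_s,\qquad\tr D_s=0.\]
Then $C_s\geq0$ and $\E C_s\leq\Id$. Define
\[\Phi_T(\pi,z)=\int_0^TI_\pi(e^sz)\,\dd s,\qquad\Lambda_T(\pi,z)=\int_0^T\E|D_s|^2\,\dd s.\]
We call $\Lambda_T$ the \emph{anisotropy}. Both quantities are equivariant under $\mathrm{SL}_d(\R)$, so we may always reduce to $z=\Id$.

\begin{lem}\label{hess}
The Riemannian Hessian of $\Phi_T(\pi,\cdot)$ at $z$ satisfies
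\[\Big|\nabla^2\Phi_T[H,H]-\frac14\int_0^T\E\big|[D_s,H]\big|^2\,\dd s\Big|\leq\frac12|H|^2.\]
In particular $\nabla^2\Phi_T\geq-\frac12$, and $\Delta\Phi_T=\frac d4\Lambda_T+O(1)$.
\end{lem}

\textbf{Proof:}

Take $z=\Id$. By (\ref{der}),
\[\frac{\dd^2}{\dd u^2}\Big|_{u=0}I_\pi(e^se^{uH})=\tfrac12\E\tr(C_sH^2-C_sHC_sH)=\tfrac12\E\tr\big((C_s-C_s^2)H^2\big)+\tfrac14\E\big|[C_s,H]\big|^2.\]
Polarizing (\ref{der}) also gives $\frac{\dd}{\dd s}\E C_s=\E(C_s-C_s^2)$. So the first term integrates to $\frac12\tr((\E C_T-\E C_0)H^2)$, which is at most $\frac12|H|^2$ in absolute value. Finally, the sum of $|[D,H]|^2$ over an orthonormal basis of traceless symmetric matrices $H$ is $d|D|^2$, as one sees by diagonalizing $D$.
\fin

\subsection{Stochastic localization}

Take $z=\Id$. Let $B$ be a Brownian motion independent of $X$, and put $Y_t=X+B_t/t$. This is an observation with precision $t\,\Id$, and it is a sufficient statistic for $(Y_u)_{u\leq t}$. Let $\pi_t$ be the conditional law of $X$ given $Y_t$, with mean $m_t$ and covariance $A_t$. The process $\tilde W_t=tY_t-\int_0^tm_u\,\dd u$ is a Brownian motion in the filtration of $Y$. The localization equations \cite{Eld,EAM} state that
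\[\dd m_t=A_t\,\dd\tilde W_t,\qquad\dd A_t=-A_t^2\,\dd t+\int(x-m_t)^{\otimes3}\,\dd\pi_t(x)\cdot\dd\tilde W_t.\]
Set $t=e^s$ and $\dd W_s=t^{-1/2}\dd\tilde W_t$. Then $W$ is a Brownian motion in the time $s\geq 0$, and $C_s=tA_t$ satisfies
\begin{equation}\label{sde}
\dd C=(C-C^2)\,\dd s+\sum_k\Theta_k\,\dd W^k,
\end{equation}
where $(\Theta_k)_{ij}=\Theta_{ijk}$ is a \emph{symmetric} $3$-tensor. Both $C$ and $\Theta$ are bounded on bounded time intervals. Write $\Theta_k=\gamma_k\Id+\sigma_k$ with $\tr\sigma_k=0$. The drift of $c$ is $c-c^2-|D|^2/d$, and the drift of $D$ is the traceless part of $D-2cD-D^2$.

Put $\delta(c)=\min(c,1)(1-c)^2$. Fix a smooth function $\chi$ which equals $0$ on $[0,\frac13]$, equals $1$ on $[\frac23,\infty)$, and is strictly increasing in between.

\begin{lem}\label{ito}
Each of the quantities
\[\int_0^T\E\frac{|\Theta|^2}{(1+c)^3}\,\dd s,\qquad\int_0^T\E\,\delta(c)\,\dd s,\qquad\Big|\int_0^T\E\big[\chi(c)(C-\Id)\big]\,\dd s\Big|\]
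is $\lesssim\Lambda_T+1$, where $\Lambda_T=\Lambda_T(\pi,\Id)$.
\end{lem}

\textbf{Proof:}

Since $C\geq0$, we have $|D|\leq dc$ and $D\leq(d-1)c\,\Id$. Apply It\^o's formula to $|D|^2/(1+c)$, whose expectation lies in $[0,d^2]$. The first-order drift is $O(|D|^2)$. With $V=D/(1+c)$ and $\varepsilon_k=\sigma_k-\gamma_kV$, the second-order term is $|\varepsilon|^2/(1+c)$. Therefore
\[\int_0^T\E\frac{|\varepsilon|^2}{1+c}\,\dd s\lesssim\Lambda_T+1.\]
The symmetry of $\Theta$ gives $\sum_k(\sigma_k)_{ik}=(d-1)\gamma_i$. Hence the vector with coordinates $\sum_k(\varepsilon_k)_{ik}$ is $((d-1)\Id-V)\gamma$. As $(d-1)\Id-V\geq\frac{d-1}{1+c}\Id$, we obtain $|\gamma|\lesssim(1+c)|\varepsilon|$. Since $|V|\leq d$, also $|\Theta|\lesssim(1+c)|\varepsilon|$. This proves the first estimate.

Let now $u$ be a smooth function of $C\geq0$ with $|u|\lesssim1+c$ and $|u''|\lesssim(1+c)^{-3}$. By It\^o's formula and the first estimate,
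\begin{equation}\label{star}
\Big|\int_0^T\E\,u'(C)[C-C^2]\,\dd s\Big|\lesssim\Lambda_T+1.
\end{equation}
For $u=c/(1+c)^2$, the integrand is $c(1-c)^2/(1+c)^3+O(|D|^2)$. This controls $\delta(c)$ on $\{c\leq3\}$. Next take $u=g(c)$, where $0\leq g'\leq1$, $g=0$ on $[0,2]$ and $g'=1$ on $[3,\infty)$. The integrand is then at most $-g'(c)c(c-1)$, which controls $\delta(c)$ on $\{c\geq3\}$. The second estimate follows.

Finally, apply (\ref{star}) to the entries of $u=\chi(c)(C-\Id)$. Since $C-C^2=-(C-\Id)-(C-\Id)^2$, and $C$ is bounded where $\chi'(c)\neq0$, the integrand is $-\chi(c)(C-\Id)+O(\delta(c)+|D|^2)$. This gives the third estimate.
\fin

We deduce a Harnack inequality: the anisotropy at a single point controls $\Phi_T$ on every ball.

\begin{prop}\label{harnack}
For every $z_1\in\cH$, the Lipschitz constant of $\Phi_T(\pi,\cdot)$ on $B(z_1,R)$ is $\lesssim_R\Lambda_T(\pi,z_1)+1$.
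\end{prop}

\textbf{Proof:}

Take $z_1=\Id$, $\ell=R+1$ and $z\in B(\Id,\ell)$. Then $K=e^\ell z-\Id\geq0$. By (\ref{chain}) and (\ref{der}),
\[I_\pi(e^{s+\ell}z)-I_\pi(e^{s+\ell}\Id)\leq\tfrac12\E\log\det(\Id+KC_s)-\tfrac12\int_s^{s+\ell}\E\tr C_{s'}\,\dd s'.\]
Integrate over $[0,T]$. We have $0\leq\E\tr C_s\leq d$ and $|I_\pi(e^sz)-I_\pi(e^s\Id)|\leq d\ell/2$, so shifting the intervals of integration costs $O_R(1)$. We get
\[\Phi_T(\pi,z)-\Phi_T(\pi,\Id)\leq\int_0^T\E\,U(C_s)\,\dd s+O_R(1),\quad U(C)=\tfrac12\log\det(\Id+KC)-\tfrac\ell2\tr C.\]
The function $U$ is concave and $U(0)=0$. Since $\det z=1$, also $U(\Id)=0$. Bounding $U$ by its tangents at these two points gives
\[U(C)\leq\chi(c)\,U'(\Id)[C-\Id]+(1-\chi(c))\,U'(0)[C].\]
The last term is $O_R(\delta(c))$. By Lemma \ref{ito}, $\Phi_T(\pi,z)-\Phi_T(\pi,\Id)\lesssim_R\Lambda_T+1$.

Since $\nabla^2\Phi_T\geq-\frac12$, the upper bound at $z^{-1}$ gives a lower bound of the same order at $z$. For the same reason, the oscillation of $\Phi_T$ on $B(\Id,R+1)$ bounds its gradient on $B(\Id,R)$, up to an additive constant.
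\fin

\begin{prop}\label{diverge}
If $\pi$ is non-atomic and singular, then $\Lambda_T(\pi,z)\to\infty$ as $T\to\infty$, for every $z\in\cH$.
\end{prop}

\textbf{Proof:}

Take $z=\Id$ and assume that $\Lambda_T$ is bounded. The drift and the rate of quadratic variation of $\chi(c_s)$ are $O(\delta(c)+|\Theta|^2(1+c)^{-3})$. By Lemma \ref{ito}, $\chi(c_s)$ converges almost surely. So, almost surely, either $c_s\leq0.6$ for all large $s$, or $c_s\geq0.4$ for all large $s$. Since $\delta(c_s)$ and $|D_s|^2$ are integrable on $[0,\infty)$, almost surely
\[\int_1^\infty\tr A_t\,\dd t=d\int_0^\infty c_s\,\dd s<\infty\qquad\text{or}\qquad\int_0^\infty|C_s-\Id|^2\,\dd s<\infty.\]
We show that both events are null.

\emph{First event.} Let $h_t=\dd\pi_t/\dd\pi$, so that $h_t(x)$ is proportional to $\exp(tx\cdot Y_t-t|x|^2/2)$. It\^o's formula gives
\[\dd\log h_t(X)=(X-m_t)\cdot\dd B_t+\tfrac12|X-m_t|^2\,\dd t.\]
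If $\tau$ is the first time at which $\int_1^\tau\tr A_t\,\dd t=n$, then $\E\int_1^\tau|X-m_t|^2\,\dd t\leq n$. Hence $\int_1^\infty|X-m_t|^2\,\dd t$ is finite on the first event, and $h_t(X)$ has a finite limit there. However, for all $L,r>0$,
\[\mathbb P(h_t(X)\leq L)\leq\mathbb P(|X-Y_t|>r)+L\sup_y\pi(B(y,r)).\]
As $\pi$ is non-atomic, $h_t(X)\to\infty$ in probability. So this event is null.

\emph{Second event.} Let $p_t$ be the density of $Y_t$ and put $v_s=\sqrt t\,(m_t-Y_t)=t^{-1/2}\nabla\log p_t(Y_t)$. We have $\dd Y_t=t^{-1}((m_t-Y_t)\,\dd t+\dd\tilde W_t)$ and $\partial_tp_t=-\Delta p_t/2t^2$. It follows that
\[\dd v=-\tfrac12v\,\dd s+(C-\Id)\,\dd W,\qquad\dd\log p_t(Y_t)=v\cdot\dd W+\tfrac12|v|^2\,\dd s.\]
If $\tau$ is the first time at which $\int_0^\tau|C-\Id|^2\,\dd s=n$, the first equation gives $\E\int_0^\tau|v|^2\,\dd s\leq\E|v_0|^2+n$. Hence $\int_0^\infty|v|^2\,\dd s$ is finite on the second event, and $p_t(Y_t)$ has a finite limit there. However, if $K$ is a compact Lebesgue-null set and $K_r$ is its $r$-neighbourhood,
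\[\mathbb P(p_t(Y_t)\leq L)\leq\pi(\R^d\setminus K)+\mathbb P(|X-Y_t|>r)+L\,\mathrm{Leb}(K_r).\]
As $\pi$ is singular, $p_t(Y_t)\to\infty$ in probability. So this event is null too, which is absurd.
\fin

\subsection{Proof of Proposition \ref{flat}}

\begin{defi}\label{defprof}
A function $f:\cH\to\R$ is a \emph{profile} if it is a locally uniform limit of finite sums
\[f_k=a_k+\sum_jt_{k,j}\,\Phi_{T_{k,j}}(\pi_{k,j},\cdot),\qquad a_k\in\R,\quad t_{k,j}\geq0,\quad\sum_jt_{k,j}\underset{k\to\infty}{\longrightarrow}0,\]
where the $\pi_{k,j}$ are compactly supported probability measures on $\R^d$.
\end{defi}

Profiles form a convex cone, closed under locally uniform limits. This cone is invariant under linear maps of determinant $\pm1$, so the notion makes sense on each $\cH_x$.

Let $f=\lim f_k$ be a profile. By Lemma \ref{hess}, $\nabla^2f_k\geq-o(1)$. So $f$ is convex, and its distributional Laplacian is non-negative.

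Assume that $f$ is constant on an irreducible closed convex set $S$. By \cite[Theorem 1.6]{CG}, $S$ is the closure of a totally geodesic submanifold $Y$ which is relatively open in $S$. Since $d\geq2$, the set $S$ is not a point. For $z\in Y$, the geodesic from $z$ to any point of $S$ is tangent to $Y$.

Let $D$ be a traceless symmetric matrix which commutes with all $H\in T_zY$. The images by $z^{-1/2}$ of its eigenspaces are orthogonal for every $z^{1/2}e^Hz^{1/2}$ with $H\in T_zY$, hence for every element of $S$. Irreducibility gives $D=0$.

Choose a smooth compactly supported probability density $\eta$ on $Y$. By compactness there is $\epsilon>0$ such that, at all points $z$ of its support, $\frac14\sum_H|[D,H]|^2\geq\epsilon|D|^2$ for all traceless symmetric $D$. Here $H$ runs over an orthonormal basis of $T_zY$. Put $\Lambda^k=\sum_jt_{k,j}\Lambda_{T_{k,j}}(\pi_{k,j},\cdot)$. As $Y$ is totally geodesic, Lemma \ref{hess} gives
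\[\epsilon\int_Y\eta\,\Lambda^k\leq\int_Y\eta\,\Delta_Yf_k+o(1)=\int_Yf_k\,\Delta_Y\eta+o(1)\underset{k\to\infty}{\longrightarrow}0.\]
So there are points $z_k$ in the support of $\eta$ with $\Lambda^k(z_k)\to0$. By Proposition \ref{harnack}, the Lipschitz constant of $f_k$ on any fixed ball tends to $0$. Hence $f$ is constant.
\fin

\section{Blowing up a singular stationary measure}

\subsection{Notations}

A \emph{logarithm with constant $Q$} is a Borel family of maps $L_x:M\to T_xM\cup\{\infty\}$, $x\in M$, such that $|L_x(y)|\geq\dist(x,y)/Q$ for all $x,y$, and
\[|L_x(y)-\exp_x^{-1}(y)|\leq Q\dist(x,y)^{1+\alpha}\qquad\text{if }\dist(x,y)\leq1/Q.\]
Distances and the exponential map refer to $z_0$, and $1/Q$ is taken smaller than the injectivity radius. For a probability measure $\nu$ on $M$ and an inner product $J$ on $T_xM$, set
\[i^L_\nu(x,J)=-\frac d2-\E\log\int\exp\big(-\tfrac12|\xi-L_x(y)|_J^2\big)\,\dd\nu(y),\]
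where $\xi\in T_xM$ has law $N_J$. Points with $L_x(y)=\infty$ do not contribute to the integral.

\begin{lem}\label{logs}
Let $\beta=\alpha/4$. The following estimates hold for all $s\geq0$, uniformly in the probability measure $\nu$.
\begin{itemize}
\item[(i)] If $L,L'$ are logarithms with constant $Q$ and $z$ is a field within distance $Q$ of $z_0$, then
\[\int\big|i^L_\nu(x,e^sz(x))-i^{L'}_\nu(x,e^sz(x))\big|\,\dd\nu(x)\lesssim_Qe^{-\beta s}.\]
\item[(ii)] If $z$ is a smooth field, there is a concave function $\mathcal E_s$ of $\nu$ such that
\[\int i^L_\nu(x,e^sz(x))\,\dd\nu(x)=\mathcal E_s(\nu)+O_{Q,z}(e^{-\beta s}).\]
\end{itemize}
\end{lem}

\textbf{Proof:}

Let $r=\min(e^{-s/2},1/Q)$ and $m(x)=\nu(B(x,r))$. Covering $M$ by $O(r^{-d})$ balls of radius $r/2$ gives $\nu\{m\leq t\}\lesssim r^{-d}t$. Consequently,
\begin{equation}\label{mass}
\int\log\frac1m\,\dd\nu\lesssim1+s,\qquad\int_{\{m<e^{-s^2}\}}\Big(1+\log\frac1m\Big)\dd\nu\lesssim e^{-s}.
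\end{equation}

(i) Let $J=e^sz(x)$, and let $Z(\xi)$ and $Z'(\xi)$ be the inner integrals which define $i^L_\nu$ and $i^{L'}_\nu$. Restricting the integral to $B(x,r)$ shows that
\begin{equation}\label{crude}
0\leq-\log Z(\xi)\leq\log\frac1{m(x)}+\frac12\big(|\xi|_J+O(1)\big)^2,
\end{equation}
and likewise for $Z'$. By (\ref{mass}), this settles the case of bounded $s$. It also shows that the pairs $(x,\xi)$ with $m(x)<e^{-s^2}$ or $|\xi|_J>s$ contribute $O(e^{-s})$.

For the other pairs and $s$ large, $Z$ and $Z'$ are at least $e^{-2s^2}$. Choose a constant $Q'$ such that $\dist(x,y)\geq Q'sr$ implies $|L_x(y)|_J\geq4s$ and $|L'_x(y)|_J\geq4s$. Such points $y$ contribute at most $e^{-9s^2/2}$ to $Z$ and to $Z'$. For the remaining $y$, the two exponents differ by $O(s^{2+\alpha}r^\alpha)$. Hence $|\log Z-\log Z'|\lesssim e^{-\beta s}$.

(ii) Let $k_s(x,y)=\exp(-\frac12e^s\dist_z(x,y)^2)$ and $P(y)=\int k_s(x,y)\,\dd\nu(x)$. Define
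\[\mathcal E_s(\nu)=-\frac d2-\Big(\frac{e^s}{2\pi}\Big)^{d/2}\int P\log P\,\dd\vol.\]
This is concave in $\nu$, and it is the $\nu$-integral of
\[j(x)=-\frac d2-\Big(\frac{e^s}{2\pi}\Big)^{d/2}\int k_s(x,y)\log P(y)\,\dd\vol(y).\]
By (i), we may take for $L_x$ the inverse of the exponential map of $z$ near $x$, and $\infty$ elsewhere. The bound (\ref{crude}) holds for $P(y)$, with $e^{s/2}\dist_z(x,y)$ in place of $|\xi|_J$. So we may again assume that $s$ is large, and discard the pairs $(x,y)$ with $m(x)<e^{-s^2}$ or $\dist_z(x,y)>sr$.

On the rest, put $\xi=L_x(y)$. In this coordinate, the measure $(e^s/2\pi)^{d/2}k_s(x,\cdot)\vol$ is $(1+O(sr))N_J$. Moreover $e^s\dist_z(y,y')^2=|\xi-L_x(y')|_J^2+O(s^3r)$ when $\dist(x,y')\lesssim sr$. The argument of (i) gives $|\log P(y)-\log Z(\xi)|\lesssim e^{-\beta s}$. Together with (\ref{mass}) and (\ref{crude}), this shows that $j$ and $i^L_\nu(\cdot,e^sz)$ differ by $O(e^{-\beta s})$ in $L^1(\nu)$.
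\fin

We now fix a logarithm. Choose finitely many smooth charts $U_i$ in which $\vol$ is the Lebesgue measure, compact sets $K_i\subset U_i$, and a Borel partition $M=\bigsqcup M_i$ with $\overline{M_i}$ contained in the interior of $K_i$. Over $K_i$, the chart identifies $\cH_x$ with $\cH$. For $x\in M_i$, let $L_x(y)=y-x$ in this chart if $y\in K_i$, and $L_x(y)=\infty$ otherwise.

From now on $\nu$ is the stationary measure of Theorem \ref{blow}. For $z\in\cH_x$, respectively for a field $z$, we put
\[\varphi_T(x,z)=\int_0^Ti^L_\nu(x,e^sz)\,\dd s,\qquad F_T(z)=\int\varphi_T(x,z(x))\,\dd\nu(x).\]
Implicit constants may depend on $\mu$ and on the charts, but never on $T$.

\begin{lem}\label{super}
For every smooth field $z$ and every $n\geq1$, we have $\int F_T(g^*z)\,\dd\mu^{*n}(g)\leq F_T(z)+O_{z,n}(1)$.
\end{lem}

\textbf{Proof:}

Let $g$ be in the support of $\mu^{*n}$. Since $g$ preserves the volume, $g^*z$ is a field. The maps $L'_x(y)=(\dd_xg)^{-1}L_{gx}(gy)$ form a logarithm, with a constant which does not depend on $g$. By definition, $i^{L'}_\nu(x,e^sg^*z(x))=i^L_{g_*\nu}(gx,e^sz(gx))$. Lemma \ref{logs} therefore gives
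\[\int i^L_\nu(x,e^sg^*z(x))\,\dd\nu(x)=\mathcal E_s(g_*\nu)+O_{z,n}(e^{-\beta s}).\]
By concavity and stationarity, $\int\mathcal E_s(g_*\nu)\,\dd\mu^{*n}(g)\leq\mathcal E_s(\nu)$. We apply Lemma \ref{logs}(ii) to $\nu$ and integrate in $s$.
\fin

\subsection{Proof of Theorem \ref{blow}}

\emph{First step: restriction to subsets.} Let $E\subset M_i$ be a Borel set with $\nu(E)>0$. Let $\nu_E$ be the normalized restriction of $\nu$ to $E$, viewed in $\R^d$. For $x\in M_i$, the number $i^L_\nu(x,J)$ is the relative entropy $\mathrm{KL}(\delta_x*N_J\,\|\,\nu|_{K_i}*N_J)$. Hence
\[\int i^L_\nu(x,J)\,\dd\nu_E(x)=I_{\nu_E}(J)+\mathrm{KL}(\nu_E*N_J\,\|\,\nu|_{K_i}*N_J).\]
The last term lies between $0$ and $\log(1/\nu(E))$, and it is non-decreasing in $J$ by the data processing inequality. If $\dist(z,z')\leq\ell$, its value at $e^sz$ thus lies between its values at $e^{s-\ell}z'$ and $e^{s+\ell}z'$. Integrating in $s$, we obtain
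\begin{equation}\label{local}
\int_E\varphi_T(x,z)\,\dd\nu(x)=\nu(E)\Phi_T(\nu_E,z)+e(z),\qquad z\in\cH,
\end{equation}
where the function $e$ is Lipschitz with constant at most $h(E):=\nu(E)(1+\log(1/\nu(E)))\leq1$.

Fix a smooth probability density $\eta$ on $\cH$, supported in $B(\Id,1)$, and set
\[n_T(x)=\int_\cH\varphi_T(x,z)\,\Delta\eta(z)\,\dd z,\qquad N_T=\int n_T\,\dd\nu.\]
By (\ref{local}) and Lemma \ref{hess},
\begin{equation}\label{size}
\int_En_T\,\dd\nu=\frac d4\,\nu(E)\int_\cH\eta(z)\Lambda_T(\nu_E,z)\,\dd z+O(h(E)).
\end{equation}
Taking $E=M_i$ and using Proposition \ref{diverge}, we see that $N_T\to\infty$. Taking $E=M_i\cap\{n_T<0\}$, we see that the negative part of $n_T$ is bounded in $L^1(\nu)$.

Now average Proposition \ref{harnack} over $z_1$ with the density $\eta$, and combine it with (\ref{local}) and (\ref{size}). For a suitable constant $a$ and all $z,z'\in B(\Id,R)$, this gives
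\begin{equation}\label{lip}
\Big|\int_E\big(\varphi_T(x,z)-\varphi_T(x,z')\big)\,\dd\nu(x)\Big|\lesssim_R\dist(z,z')\Big(\int_En_T\,\dd\nu+a\,h(E)\Big).
\end{equation}

\emph{Second step: variable fields.} Let $z,z'$ be fields which, in the charts, take values in $B(\Id,R)$. Suppose that $\dist(z(x),z'(x))\leq\epsilon$ for all $x$, where $0<\epsilon\leq2R$. We claim that, once $N_T\geq0$,
\begin{equation}\label{fields}
|F_T(z)-F_T(z')|\lesssim_R\epsilon N_T+1.
\end{equation}
Suppose first that both fields are constant on each cell of a partition into $q$ cells which refines $(M_i)$. The sum of $h(E)$ over the cells is at most $1+\log q$. So (\ref{lip}) bounds the left-hand side by $O_R(\epsilon(N_T+1+\log q))$.

In general, choose $2^{-j}$-nets of $B(\Id,R)$ with $\exp(O_R(j+1))$ points. Let $z_j$ and $z'_j$ be Borel choices of nearest points of the $j$-th net. The previous case gives
\[|F_T(z_j)-F_T(z_{j+1})|\lesssim_R2^{-j}(N_T+j+1),\]
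and likewise for $z'$. For fixed $T$, we have $F_T(z_j)\to F_T(z)$ by dominated convergence, thanks to (\ref{mass}) and (\ref{crude}). Let $k\geq0$ be minimal with $2^{-k}\leq\epsilon$. Summing over $j\geq k$, and comparing $z_k$ with $z'_k$ by the previous case, we obtain (\ref{fields}).

\emph{Third step: passage to the limit.} Consider the signed measures
\[\rho_{i,T}=\frac{n_T}{N_T}\,\nu|_{M_i},\qquad\tau_{i,T,z}=\frac{\varphi_T(\cdot,z)-\varphi_T(\cdot,\Id)}{N_T}\,\nu|_{M_i}\qquad(z\in\cH).\]
The negative part of $\rho_{i,T}$ tends to $0$ in norm. Apply (\ref{lip}) to the two parts of a Borel set $E$ on which the integrand has constant sign. For $z,z'\in B(\Id,R)$ we get
\[|\tau_{i,T,z}-\tau_{i,T,z'}|(E)\lesssim_R\dist(z,z')\big(\rho_{i,T}(E)+2a/N_T\big).\]
Hence, along a sequence $T\to\infty$, the measures $\rho_{i,T}$ converge weakly to positive measures $\rho_i$ on $\overline{M_i}$, and $\tau_{i,T,z}$ converges weakly to $f_i(\cdot,z)\rho_i$ for every $z$. Here $f_i$ is Borel, $f_i(x,\Id)=0$, and $f_i(x,\cdot)$ is $O_R(1)$-Lipschitz on $B(\Id,R)$. The convergence also holds on every Borel set with $\rho_i$-null boundary. The sum $\rho=\sum\rho_i$ is a probability measure.

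Let $E$ have $\rho_i$-null boundary and $\rho_i(E)>0$. By (\ref{local}), the $\rho_i$-average of $f_i(x,\cdot)$ over $E$ is the locally uniform limit of
\[\frac{\nu(E\cap M_i)}{N_T\,\rho_i(E)}\Big(\Phi_T(\nu_{E\cap M_i},\cdot)-\Phi_T(\nu_{E\cap M_i},\Id)\Big).\]
So it is a profile. Take a refining sequence of finite partitions into sets with $\rho$-null boundary, with diameters tending to $0$. By martingale convergence, $f_i(x,\cdot)$ is a profile for $\rho_i$-almost every $x$. Moreover $\int\tau_{i,T,z}\,\Delta\eta(z)\,\dd z=\rho_{i,T}$, so that
\begin{equation}\label{nonconst}
\int_\cH f_i(x,z)\,\Delta\eta(z)\,\dd z=1\qquad\text{for $\rho_i$-almost every }x.
\end{equation}
Viewing each $f_i(x,\cdot)$ as a function on $\cH_x$, define
\[f_x=\sum_i\frac{\dd\rho_i}{\dd\rho}(x)\,f_i(x,\cdot).\]
After setting $f_x=0$ on a $\rho$-null set, this is a Borel family of profiles which satisfies (ii). Each summand has a non-negative Laplacian, and by (\ref{nonconst}) one of these Laplacians is non-zero. This proves (i).

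It remains to prove (iii). Put $F(z)=\int f_x(z(x))\,\dd\rho(x)$. If $z$ and $z'$ are continuous fields, then
\[\frac{F_T(z)-F_T(z')}{N_T}\longrightarrow F(z)-F(z').\]
Indeed, by (\ref{fields}) and (ii), we may replace them by uniformly close fields which are constant, in the $i$-th chart, on the cells of a fine partition with $\rho$-null boundaries. For those, the convergence was established above.

Let $z$ be smooth. Divide the inequality of Lemma \ref{super} by $N_T$. By (\ref{fields}), dominated convergence applies in the variable $g$, and we get $\int F(g^*z)\,\dd\mu^{*n}(g)\leq F(z)$. Finally, an arbitrary field is the limit of a uniformly bounded sequence of smooth fields, almost everywhere for $\rho+\mu^{*n}*\rho$. Using (ii) and dominated convergence, we obtain (iii) for all fields.
\fin

\section{Classification of stationary measures}

\subsection{Proof of Theorem \ref{main}}

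Let $\nu$ be stationary, and write $\nu=\nu_{ac}+\nu_{sc}+\nu_{at}$ for its absolutely continuous, singular non-atomic and atomic parts. The measure $\mu*\nu_{ac}$ is absolutely continuous and at most $\nu$. It is therefore at most $\nu_{ac}$, and equal to it since the masses agree. Likewise, $\mu*\nu_{sc}$ is non-atomic and at most $\nu_{sc}+\nu_{at}$, so it equals $\nu_{sc}$. Thus the three parts are stationary.

Assume, for a contradiction, that $\nu_{sc}\neq0$. Let $\rho$ and $(f_x)$ be given by Theorem \ref{blow}. Choose $n$ with $\kappa n-a_0\geq\sqrt d$. Then choose $R>0$ such that $\dist(z_0(x),g^*z_0(x))^2\leq2R$ for all $x\in M$ and all $g$ in the support of $\mu^{*n}$. Let $z_*(x)$ be a Borel choice of a point where $f_x$ is minimal on $B(z_0(x),R)$. For all $g$ and $x$,
\begin{equation}\label{close}
\dist(g^*z_*(x),g^*z_0(x))=\dist(z_*(gx),z_0(gx))\leq R.
\end{equation}

\emph{First step: $z_*(x)$ is a global minimum.} Put
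\[G(x)=\int\big[f_x(g^*z_*(x))-f_x(z_*(x))\big]\,\dd\mu^{*n}(g).\]
If $z_*(x)$ is a global minimum of $f_x$, then $G(x)\geq0$. Otherwise, apply Lemma \ref{ball} in a $z_0(x)$-orthonormal basis, with $z=g^*z_*(x)$ and $z'=g^*z_0(x)$. Since $|\omega_k|_{z'}=|\dd_xg\,\omega_k|$, inequality (\ref{UE}) gives
\[G(x)\geq\lambda\Big(2(\kappa n-a_0)\sum_kc_k-1\Big)\geq\lambda>0.\]
But $\int G\,\dd\rho\leq0$ by Theorem \ref{blow}(iii). Hence, for $\rho$-almost every $x$, the point $z_*(x)$ belongs to the closed convex set $S_x$ of global minima of $f_x$.

\emph{Second step: $S_x$ is irreducible.} Apply Theorem \ref{blow}(iii) to $z_*$ and to any integer $m\geq1$. The integrand is now non-negative, so it vanishes almost everywhere. Thus, for $\rho$-almost every $x$ and every $m$, we have $g^*z_*(x)\in S_x$ for $\mu^{*m}$-almost every $g$.

Fix such an $x$, and suppose that $T_xM=W\oplus W'$ is orthogonal for all $z\in S_x$, with $W,W'\neq0$. Let $\omega$ and $\omega'$ be unit decomposable vectors representing $W$ and $W'$. On $S_x$, the product $|\omega|_z|\omega'|_z$ equals $|\omega\wedge\omega'|_z$. This does not depend on $z$, because all elements of $\cH_x$ have the same volume. On the other hand, (\ref{close}) and (\ref{UE}) give
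\[\int\log\big(|\omega|_{g^*z_*(x)}|\omega'|_{g^*z_*(x)}\big)\,\dd\mu^{*m}(g)\geq2(\kappa m-a_0)-dR,\]
which tends to infinity with $m$. So $S_x$ is irreducible.

By Proposition \ref{flat}, $f_x$ is constant for $\rho$-almost every $x$. This contradicts Theorem \ref{blow}(i). Hence $\nu_{sc}=0$.

\emph{Third step: invariance.} The density $h$ of $\nu_{ac}$ satisfies $h=\int h\circ g^{-1}\,\dd\mu(g)$. Since $\vol$ is invariant, Jensen's inequality for the strictly convex function $t\mapsto\sqrt{1+t^2}$ is an equality after integration over $M$. So $h\circ g^{-1}=h$ for $\mu$-almost every $g$. Preserving a measure is a closed condition on $g$, so $\nu_{ac}$ is $\Gamma_\mu$-invariant.

If $\nu_{at}\neq0$, its atoms of largest mass form a finite set. By stationarity this set is invariant under $\mu$-almost every $g$, hence under $\Gamma_\mu$. Removing it and repeating the argument, we see that $\nu_{at}$ is a sum of uniform measures on finite orbits.

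Finally, if $\nu$ is ergodic and absolutely continuous, the invariant function $h$ is constant on $\{h>0\}$.
\fin

\subsection{Proof of Corollary \ref{equi}}

We use a drift function, as in \cite{EM}. Choose $n$ with $\kappa n-a_0\geq1$. For $t>0$ small, (\ref{UE}) with $k=1$ and a second-order expansion in $t$ give $\int|\dd_yg\,v|^{-t}\,\dd\mu^{*n}(g)\leq1-t/2$ for all unit tangent vectors $v$. Since the support of $\mu^{*n}$ is bounded in $C^{1+\alpha}$, there are $q<1$ and $a>0$ such that
\[\int\dist(gy,gy')^{-t}\,\dd\mu^{*n}(g)\leq q\dist(y,y')^{-t}+a\qquad(y\neq y').\]
Let $O$ be a finite orbit and $V(y)=\sum_{y'\in O}\dist(y,y')^{-t}$. Then $\int V(gy)\,\dd\mu^{*n}(g)\leq qV(y)+a|O|$. As $x\notin O$, the integrals of $V$ against the measures $\mu^{*m}*\delta_x$ are bounded. Every limit point $\nu$ of the averages therefore satisfies $\nu(O)=0$.

Such a limit point is stationary and charges no finite orbit. By Theorem \ref{main}, it is absolutely continuous and invariant. If $\vol$ is ergodic, it equals $\vol$.
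\fin

\subsection{Application}

We return to the actions considered in \cite{Bou}. Let $G$ be a connected real Lie group of dimension at least two, with Lie algebra $\mathfrak g$, and let $\Lambda$ be a cocompact lattice. An affine transformation of $G/\Lambda$ is a translation by some $g\in G$ composed with an automorphism $\sigma$ preserving $\Lambda$. Its \emph{linear part} is $\mathrm{Ad}(g)\circ\dd_e\sigma\in\mathrm{GL}(\mathfrak g)$.

\begin{prop}\label{perturb}
Let $\mu_0=\sum_{j=1}^rp_j\delta_{g_j}$, with all $p_j>0$, be a probability measure on the affine transformations of $G/\Lambda$. Assume that the Zariski closure $H$ of the group generated by the linear parts is Zariski-connected, semisimple without compact factors, and irreducible on $\mathfrak g$.

If $g'_1,\dots,g'_r$ are volume-preserving $C^{1+\alpha}$ diffeomorphisms which are close enough to $g_1,\dots,g_r$ in the $C^1$ topology, then the conclusions of Theorem \ref{main} and Corollary \ref{equi} hold for $\sum_jp_j\delta_{g'_j}$.
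\end{prop}

\textbf{Proof:}

Uniform expansion in every dimension is $C^1$-open, so it suffices to check it for $\mu_0$. In a right-invariant frame, the derivative of an affine transformation is its linear part.

Fix $1\leq k<\dim\mathfrak g$, and decompose $\bigwedge^k\mathfrak g$ into its $H$-fixed part and non-trivial irreducible summands. A non-zero decomposable vector is never fixed, since $\mathfrak g$ has no proper non-zero invariant subspace. By compactness, there is $\epsilon>0$ such that every decomposable unit vector has a component of norm at least $\epsilon$ in one of the non-trivial summands.

On each of these summands, $H$ acts strongly irreducibly, with determinant one and unbounded image. By Furstenberg's theorem, in the uniform form of \cite[Lemma 4.1]{EM}, the integral $\int\log(|gv|/|v|)\,\dd\mu_0^{*n}(g)$ tends to infinity with $n$, uniformly over the non-zero vectors $v$ of the summand. This gives the required expansion.
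\fin

Proposition \ref{perturb} applies, for instance, to Zariski-dense groups of translations of a compact quotient of $\mathrm{PSL}_n(\R)$, and to Zariski-dense subgroups of $\mathrm{SO}(2,1)\cap\mathrm{SL}_3(\Z)$ acting on $\mathbb T^3$. In both examples the unperturbed walk has a zero Lyapunov exponent.

\begin{small}
\begin{thebibliography}{BFLM11}

\bibitem[BQ11]{BQ} Y.~Benoist and J.-F.~Quint. Mesures stationnaires et ferm\'es invariants des espaces homog\`enes. \emph{Ann. of Math.} 174 (2011).

\bibitem[Bou16]{Bou} M.~Bouljihad. Existence of rigid actions for finitely-generated non-amenable linear groups. arXiv preprint, June 2016.

\bibitem[BFLM11]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss and S.~Mozes. Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus. \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem[BEFR25]{BEFR} A.~Brown, A.~Eskin, S.~Filip and F.~Rodriguez Hertz. Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method. arXiv preprint, 2025.

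\bibitem[BR17]{BR} A.~Brown and F.~Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem[CG72]{CG} J.~Cheeger and D.~Gromoll. On the structure of complete manifolds of nonnegative curvature. \emph{Ann. of Math.} 96 (1972).

\bibitem[Chu20]{Chu} P.~N.~Chung. Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces. arXiv preprint, 2020.

\bibitem[DD25]{DD} J.~DeWitt and D.~Dolgopyat. Conservative coexpanding on average diffeomorphisms. arXiv preprint, 2025.

\bibitem[EK03]{EK} M.~Einsiedler and A.~Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.} 56 (2003).

\bibitem[EAM22]{EAM} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem[Eld13]{Eld} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

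\bibitem[Ell23]{Ell} R.~Elliott Smith. Uniformly expanding random walks on manifolds. \emph{Nonlinearity} 36 (2023).

\bibitem[EM04]{EM} A.~Eskin and G.~Margulis. Recurrence properties of random walks on finite volume homogeneous manifolds. In \emph{Random walks and geometry}, de Gruyter, 2004.

\bibitem[Fur98]{Fur} H.~Furstenberg. Stiffness of group actions. In \emph{Lie groups and ergodic theory (Mumbai, 1996)}, Tata Inst. Fund. Res., 1998.

\bibitem[GSV05]{GSV} D.~Guo, S.~Shamai and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51 (2005).

\bibitem[Hoc14]{Hoc} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180 (2014).

\bibitem[Ioa10]{Ioa} A.~Ioana. Relative property (T) for the subequivalence relations induced by the action of $\mathrm{SL}_2(\Z)$ on $\mathbb T^2$. \emph{Adv. Math.} 224 (2010).

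\bibitem[IS13]{IS} A.~Ioana and Y.~Shalom. Rigidity for equivalence relations on homogeneous spaces. \emph{Groups Geom. Dyn.} 7 (2013).

\bibitem[KLM09]{KLM} M.~Kapovich, B.~Leeb and J.~Millson. Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity. \emph{J. Differential Geom.} 81 (2009).

\bibitem[PP09]{PP} M.~Payar\'o and D.~Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory} 55 (2009).

\bibitem[Pot22]{Pot} R.~Potrie. A remark on uniform expansion. \emph{Rev. Un. Mat. Argentina} 64 (2022).

\end{thebibliography}
\end{small}

\end{document}
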